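\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\distT}[1]{\lVert#1\rVert_{\T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Imm}{Im}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=3pt}
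\allowdisplaybreaks[2]
\title[Explicit lower bounds for the critical AMO spectrum]{The spectrum of critical AMO has Hausdorff dimension at least $1/4$ for almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B36; Secondary 28A78, 11K50, 11N35}
\keywords{Critical almost Mathieu operator, Hausdorff dimension, large sieve, Sudler products}

\begin{document}
\begin{abstract}
We prove that for almost every frequency the spectrum of the critical almost Mathieu operator has Hausdorff dimension at least $1/4$, which is half of the universal upper bound. For the golden mean we prove that the dimension exceeds $0.485$.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

\subsection{The context}

The \emph{almost Mathieu operator} (AMO) with coupling $\lambda>0$, frequency $\alpha\in\I:=[0,1]\setminus\Q$ and phase $\theta\in\T=\R/\Z$ acts on $\ell^2(\Z)$ by
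\[
 (H_{\lambda,\alpha,\theta}\phi)_n=\phi_{n+1}+\phi_{n-1}+2\lambda\cos(2\pi(n\alpha+\theta))\phi_n .
\]
We consider the \emph{critical} coupling $\lambda=1$, which describes an electron on the isotropic square lattice in a constant magnetic field. Denote by $\Sigma_\alpha$ the spectrum of $H_{1,\alpha,\theta}$, which does not depend on $\theta$, and by $\cN_\alpha$ its density of states measure.

By the work of Last \cite{Last} and of Avila and Krikorian \cite{AK}, $\Sigma_\alpha$ is a Cantor set of zero Lebesgue measure. Becker, Jitomirskaya and Krasovsky \cite{BJK} proved that
\begin{equation}\label{eq:upper}
 \dim_H\Sigma_\alpha\le 1/2\qquad\text{for every }\alpha\in\I .
\end{equation}
Computations suggest that this is nearly attained: for the golden mean, Wilkinson and Austin \cite{WA} found a box-counting dimension of about $0.498$. The related prediction of diffusive transport was recently confirmed for almost every $\alpha$ by Li and You \cite{LY}. On the other hand, $\dim_H\Sigma_\alpha=0$ when $\alpha$ is exponentially well approximated by rationals \cite{ALSZ}, so any lower bound must use the arithmetic of $\alpha$.

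Helffer, Liu, Qu and Zhou \cite{HLQZ} obtained positive dimension for a dense null set of frequencies. Qu and Wang \cite{QW} then found an absolute constant $d>0$ such that $\dim_H\Sigma_\alpha\ge d$ for almost every $\alpha$. Their argument gains a small factor at each partial quotient of size at least $2048$, and the constant it produces is below $10^{-6}$.

\subsection{Main results}

We bring the almost sure lower bound within a factor two of \eqref{eq:upper}.

\begin{theorem}\label{thm:main}
For Lebesgue a.e.\ $\alpha\in\I$,
\[
 \dim_H\Sigma_\alpha\ge \frac14 .
\]
\end{theorem}

For individual frequencies a second method comes much closer to $1/2$. It is expressed through the Sudler products
\begin{equation}\label{eq:sudler}
 P_k(\alpha):=\prod_{j=1}^k|2\sin(\pi j\alpha)|,\qquad t_k(\alpha):=\frac{P_{2k}(\alpha)}{P_k(\alpha)^4}.
\end{equation}
Write $\underline d_\nu(E):=\liminf_{r\downarrow0}\log\nu(B(E,r))/\log r$ for the lower local dimension of a measure $\nu$.

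\begin{theorem}\label{thm:golden}
Let $\alpha\in\I$ be of bounded type, and suppose that $\sum_{k\le n}t_k(\alpha)^2=O(n^\tau)$. Then $\underline d_{\cN_\alpha}(E)\ge1/(2+\tau)$ for $\cN_\alpha$-a.e.\ $E$, and hence
\[
 \dim_H\Sigma_\alpha\ge\frac1{2+\tau}.
\]
For the golden mean $\omega=(\sqrt5-1)/2$ one may take $\tau=0.0615$, so that
\[
 \dim_H\Sigma_\omega>0.485 .
\]
\end{theorem}

\begin{remark}
(i) Bellissard conjectured that $\dim_H\Sigma_\alpha$ is almost surely constant (see \cite[Remark~1.2]{QW}). Theorem~\ref{thm:main} places such a constant in $[1/4,1/2]$. We do not determine the best almost sure lower bound, and we do not expect $1/4$ to be optimal.

(ii) By Theorem~\ref{thm:golden}, the constant in \eqref{eq:upper} cannot be lowered by as much as $0.015$.

(iii) The numerical inequalities in the proofs involve only elementary functions and can be checked with a pocket calculator.
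\end{remark}

Here is an outline of the proofs. We work in the framework of \cite{QW}: the chiral gauge of \cite{BJK} leads to a half-line Jacobi matrix whose spectral measure $\mu$ lives on $\Sigma_\alpha$, and growth of the orthonormal polynomials $u_j$ of $\mu$ gives regularity of $\mu$. We obtain this growth in a different way. The discrete Wigner function of the sequence $(u_j(E))$, sampled along the orbit of the rotation, turns out to be a \emph{symmetric} matrix (Lemma~\ref{lem:symmetry}). Its rows are trigonometric polynomials, so the large sieve transfers mass from short rows to long rows with good constants. Applying the resulting inequality to a suitable average over $E$, rather than to one energy, doubles the growth exponent at $\mu$-typical points. Theorem~\ref{thm:golden} rests on another exact identity: up to signs, the $t_k$ are the coefficients of $\cN_\alpha$ in the basis $(u_j)$.

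Throughout, $\distT{x}$ is the distance from $x$ to $\Z$ and balls are open. We write $f\lesssim g$ for $f\le Cg$, where $C$ may depend on $\alpha$ and on exponents that have been fixed. For standard facts on continued fractions we refer to \cite{IK}.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The Jacobi operator and its orthonormal polynomials}
Fix $\alpha\in\I$. Put $b_n(\theta):=2\sin\pi(n\alpha+\theta)$ and $b_n:=b_n(0)$, and define $J_\theta$ on $\ell^2(\Z)$ by
\[
 (J_\theta\phi)_n:=b_n(\theta)\phi_{n-1}+b_{n+1}(\theta)\phi_{n+1}.
\]
By the chiral transform of \cite{BJK}, this family has spectrum $\Sigma_\alpha$ and density of states measure $\cN=\cN_\alpha$, that is,
\begin{equation}\label{eq:dos}
 \int f\dd\cN=\int_0^1\langle\delta_0,f(J_\theta)\delta_0\rangle\dd\theta .
\end{equation}
As $b_0=0$, the operator $J_0$ splits into a part $J^+$ on $\ell^2(\{0,1,\dots\})$ and a part on the negative sites, which the reflection $j\mapsto-1-j$ turns into $-J^+$. Let $\mu$ be the spectral measure of $J^+$ at $\delta_0$. Then $\supp\mu=\Sigma_\alpha$ \cite[Lemma~2.1]{QW}. The orthonormal polynomials of $\mu$ are given by
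\begin{equation}\label{eq:rec}
 u_{-1}=0,\qquad u_0=1,\qquad zu_j(z)=b_{j+1}u_{j+1}(z)+b_ju_{j-1}(z).
\end{equation}
Define
\[
 K_n(z):=\sum_{j=0}^{n-1}|u_j(z)|^2,\qquad w_j(z):=\int\frac{u_j(x)}{x-z}\dd\mu(x),\qquad m(z):=w_0(z).
\]
Since the zeros of $u_j$ are real, $K_n(z)\ge K_n(\operatorname{Re}z)$.

We say that $\alpha$ is of \emph{Roth type} if $\inf_{j\ge1}j^{1+\varepsilon}\distT{j\alpha}>0$ for every $\varepsilon>0$. This holds for a.e.\ $\alpha$ and for every $\alpha$ of bounded type. The next estimate is the one used in \cite[Section~3]{QW}; we recall the argument.

\begin{lemma}\label{lem:m}
Let $\alpha$ be of Roth type and $\varepsilon>0$. For all $n\ge1$, $E\in\R$ and $r>0$,
\[
 \tfrac12\mu(B(E,r))\le r\Imm m(E+\ii r)\lesssim rn^{1+\varepsilon}+K_n(E+\ii r)^{-1}.
\]
\end{lemma}

\begin{proof}
The first inequality is immediate. Put $z=E+\ii r$. By \cite[Lemma~3.1]{QW}, the second solution $w-mu$ equals $Hu$, where $H_{ij}=(-1)^{(i-j-1)/2}/b_{(i+j+1)/2}$ if $i-j$ is positive and odd, and $H_{ij}=0$ otherwise. The absolute row and column sums of the leading $n\times n$ block of $H$, and hence its norm, are at most $h_n:=\sum_{0<j<n}|b_j|^{-1}$. The points $j\alpha$, $0\le j<n$, are $cn^{-1-\varepsilon/2}$-separated modulo $1$, so $h_n\lesssim n^{1+\varepsilon}$. Since $\|w\|^2=\Imm m/r\le|m|/r$, restricting $mu=w-Hu$ to the first $n$ coordinates gives
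\[
 |m|\le h_n+\Bigl(\frac{|m|}{rK_n(z)}\Bigr)^{1/2}\le h_n+\frac{|m|}2+\frac1{2rK_n(z)} .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For a finite measure $\nu$ with compact support in $\R$, write
\[
 \rho_{jk}=\rho_{jk}(\nu):=\int u_ju_k\dd\nu .
\]

\begin{lemma}\label{lem:power}
For Lebesgue a.e.\ $\alpha\in\I$ and every $\varepsilon>0$ there is $n_0$ such that, for all $n\ge n_0$ and all $\nu$,
\[
 \sum_{j+k<n}\rho_{jk}^2\ge n^{1/3-\varepsilon}\rho_{00}^2 .
\]
\end{lemma}

The proof of Lemma~\ref{lem:power} is given in Section~\ref{sec:power}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha$ be of Roth type and satisfy Lemma~\ref{lem:power}, and fix a small $\varepsilon>0$. For $n\ge n_0$ take $\dd\nu=K_n^{-1}\dd\mu$. Bessel's inequality in $L^2(\mu)$ gives $\sum_k\rho_{jk}^2\le\int u_j^2K_n^{-2}\dd\mu$. Summing over $j<n$,
\[
 n^{1/3-\varepsilon}\Bigl(\int K_n^{-1}\dd\mu\Bigr)^2\le\sum_{j+k<n}\rho_{jk}^2\le\int K_n^{-1}\dd\mu .
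\]
Thus $\int K_n^{-1}\dd\mu\le n^{-1/3+\varepsilon}$, and so $\mu\{K_n<n^{1/3-2\varepsilon}\}\le n^{-\varepsilon}$. Apply the Borel--Cantelli lemma along $n=2^l$. Since $K_n$ increases with $n$, for $\mu$-a.e.\ $E$ we have $K_n(E)\ge\frac12n^{1/3-2\varepsilon}$ for all large $n$.

For such $E$ and small $r$, Lemma~\ref{lem:m} with $n=\lceil r^{-3/4}\rceil$ gives $\mu(B(E,r))\lesssim r^{1/4-2\varepsilon}$. Letting $\varepsilon\to0$ along a sequence, we get $\underline d_\mu(E)\ge1/4$ for $\mu$-a.e.\ $E$. As $\mu(\Sigma_\alpha)=1$, the theorem follows from \cite[Proposition~2.3(a)]{Fal}.
\end{proof}

\begin{remark}
Taking $\nu$ to be a point mass in Lemma~\ref{lem:power} gives $K_n(E)^2\ge n^{1/3-\varepsilon}$ for \emph{every} real $E$. By Lemma~\ref{lem:m} with $n=\lceil r^{-6/7}\rceil$, for a.e.\ $\alpha$ the measure $\mu$ is uniformly H\"older continuous with every exponent below $1/7$. This is an explicit form of \cite[Lemma~2.2]{QW}.
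\end{remark}

\section{Proof of Lemma~\ref{lem:power}}\label{sec:power}

\subsection{A recursive lower bound}
Fix $\nu$. For an odd integer $n$ with $|n|=2h+1$, and for an integer $q\ge1$, define
\begin{equation}\label{eq:beta}
 \beta_n:=\sum_{|d|\le h}\rho_{h+d,h-d}^2,\qquad
 \Omega_q:=\{n\text{ odd}:-q<n\le q\},\qquad
 S(q):=\sum_{n\in\Omega_q}\psi(n/q)\beta_n,
\end{equation}
where $\psi(x):=1-x^2/4$. Note that $\Omega_q$ has exactly $q$ elements.

Let $Tx=\{1/x\}$ be the Gauss map and $p_k(x)/q_k(x)$ the convergents of $x\in\I$. Let $\ell(x)$ be the least $\ell$ with $q_\ell(x)\ge8$; thus $1\le\ell(x)\le5$. With $\ell=\ell(x)$, put
\begin{equation}\label{eq:QVG}
\begin{gathered}
 Q(x):=q_\ell(x),\qquad s(x):=q_{\ell-1}(x),\qquad G(x):=\log\bigl(Q(x)+\tfrac12\bigr)+0.09,\\
 V(x):=Q(x)+s(x)T^\ell x=\Bigl(\min_{1\le j\le7}\distT{jx}\Bigr)^{-1}.
\end{gathered}
\end{equation}
Observe that $G>2.23$. The key estimate holds at every scale and for every frequency.

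\begin{lemma}\label{lem:recursive}
Let $\alpha\in\I$, $k\ge0$ and $x=T^k\alpha$. Then for every $\nu$,
\[
 S\bigl(q_{k+\ell(x)}(\alpha)\bigr)\ge G(x)\,S\bigl(q_k(\alpha)\bigr).
\]
\end{lemma}

We prove Lemma~\ref{lem:recursive} in Section~\ref{sec:recursive}. To measure the length of such a step, write $q_k=q_k(\alpha)$, $p_k=p_k(\alpha)$ and
\begin{equation}\label{eq:D}
 D_k:=|q_{k-1}\alpha-p_{k-1}|^{-1}=q_k+q_{k-1}T^k\alpha .
\end{equation}
Then $D_0=1$ and $D_{k+1}=D_k/T^k\alpha$, whence
\begin{equation}\label{eq:DV}
 D_{k+\ell(x)}=V(x)D_k\qquad(x=T^k\alpha).
\end{equation}

\subsection{The average gain}
We compare the gain $G$ with the cube root of the step $V$. Let
\[
 \varphi(x):=\log G(x)-\tfrac13\log V(x).
\]

\begin{lemma}\label{lem:mean}
We have $\varphi\in L^2(0,1)$, and for every $y\in[0,1]$,
\[
 \int_0^1\varphi(x)\frac{1+y}{(1+xy)^2}\dd x>10^{-3}.
\]
\end{lemma}

\begin{proof}
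If $V(x)>t$, then $|x-p/j|<1/(jt)$ for a reduced fraction with $j\le7$. Hence
\begin{equation}\label{eq:tail}
 \Leb\{Q>t\}\le\Leb\{V>t\}\le\frac2t\Bigl(1+\frac12+\frac23+\frac12+\frac45+\frac13+\frac67\Bigr)<\frac{9.32}t .
\end{equation}
In particular $\varphi\in L^2$. Write
\[
 \varphi=f(G)-\frac13\log\frac V{Q+\frac12},\qquad f(t):=\log t-\frac t3+0.03 .
\]
The function $f$ is concave, and $f(2.23),f(3.93)>0.088$. Therefore $\varphi\ge0.088-\varphi_1-\varphi_2$, where
\[
 \varphi_1:=\int_{3.93}^{\max(G,\,3.93)}\Bigl(\frac13-\frac1t\Bigr)\dd t,\qquad
 \varphi_2:=\frac13\log^+\frac V{Q+\frac12}.
\]
If $G>3.93+t$ with $t\ge0$, then $Q>46e^t$. By \eqref{eq:tail} and Jensen's inequality,
\[
 \int_0^1\varphi_1\dd x\le0.203\int_0^\infty\Bigl(\frac13-\frac1{3.93+t}\Bigr)e^{-t}\dd t
 \le0.203\Bigl(\frac13-\frac1{4.93}\Bigr)<0.0265 .
\]

The numbers $s\le7$ and $Q\ge8$ are coprime. Each such pair occurs on two intervals of $x$, one for each continued fraction expansion of $s/Q$. On each of them $V$ runs over $(Q,Q+s)$ and $|\mathrm dx|=\mathrm dV/(sV^2)$. For $V\ge a:=Q+\frac12$ we have $V^{-2}\log(V/a)\le(V-a)/a^3$. Thus
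\[
 3\int_0^1\varphi_2\dd x\le\sum_{s=1}^7\frac{(s-\frac12)^2}s\sum_{\substack{Q\ge8\\(Q,s)=1}}\frac1{(Q+\frac12)^3}.
\]
By convexity the inner sum is at most $\int_8^\infty t^{-3}\dd t=1/128$. For even $s$ only odd $Q$ occur, and it is at most $\frac12\int_{8.5}^\infty t^{-3}\dd t=1/289$. So the right side is less than $12.42/128+9.23/289<0.129$, and $\int\varphi_2<0.043$.

The numbers $x$ and $1-x$ have the same set of convergent denominators, so $Q$, $V$, $\varphi_1$ and $\varphi_2$ are invariant under $x\mapsto1-x$. The average of the density $(1+y)/(1+xy)^2$ at $x$ and at $1-x$ is convex in $x$, hence at most $\frac12(1+y+\frac1{1+y})\le\frac54$. The integral in the lemma is therefore at least
\[
 0.088-\tfrac54(0.0265+0.043)>10^{-3}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:power}}
\begin{proof}
Regard $\alpha$ as uniformly distributed. Set $k_0=0$, $x_i=T^{k_i}\alpha$ and $k_{i+1}=k_i+\ell(x_i)$. The $k_i$ are stopping times for the sequence of partial quotients; let $\cF_i$ be generated by the first $k_i$ of them. Given $\cF_i$, the point $x_i$ has density $(1+y)/(1+xy)^2\le2$, with $y=q_{k_i-1}/q_{k_i}$. By Lemma~\ref{lem:mean}, the variables $\varphi(x_i)$ are bounded in $L^2$ and $\E[\varphi(x_i)\mid\cF_i]>10^{-3}$.

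An atom of $\cF_{i+3}$ fixes $Q(x_i)$ and $s(x_i)$, and it confines $x_{i+1}$ to a cylinder of length at most $64^{-2}$. So $\varphi(x_i)$ differs from $\E[\varphi(x_i)\mid\cF_{i+3}]$ by less than $10^{-4}$. For each $j=0,1,2$, the variables
\[
 \E[\varphi(x_i)\mid\cF_{i+j+1}]-\E[\varphi(x_i)\mid\cF_{i+j}]\qquad(i\ge0)
\]
are $L^2$-bounded martingale differences, so their averages tend to zero almost surely. Hence for a.e.\ $\alpha$ we have $\sum_{i<l}\varphi(x_i)>0$ for all large $l$. For these $l$, Lemma~\ref{lem:recursive} and \eqref{eq:DV} give
\[
 S(q_{k_l})\ge S(1)\prod_{i<l}G(x_i)\ge S(1)D_{k_l}^{1/3}\ge\tfrac34\,q_{k_l}^{1/3}\rho_{00}^2 .
\]
If $q_{k_l}\le n<q_{k_{l+1}}$, then $S(q_{k_l})\le2\sum_{j+k<n}\rho_{jk}^2$. Finally $k_{l+1}-k_l\le5$, so L\'evy's theorem gives $\log q_{k_l}/\log q_{k_{l+1}}\to1$ almost surely. None of the thresholds depends on $\nu$, and the lemma follows.
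\end{proof}

\section{Proof of Lemma~\ref{lem:recursive}}\label{sec:recursive}

\subsection{A symmetry of the Wigner function}
Fix $E\in\R$, write $u_j=u_j(E)$ and put $\zeta:=e^{\pi\ii\alpha/2}$. For integers $n\ge0$ and $y$, define
\[
 Z(n,y):=\sum_{\substack{j,k\ge0\\ j+k=n-1}}u_ju_k\,(\ii\zeta^y)^{j-k}.
\]
Interchanging $j$ and $k$ shows that $Z$ is real, and that $Z(n,y)$ is even in $y$ when $n$ is odd. The next lemma is a half-line form of Aubry self-duality. For phase-averaged quantities, self-duality is exploited in \cite{BGS,LY}.

\begin{lemma}\label{lem:symmetry}
If $n,y\ge0$ have the same parity, then $Z(n,y)=Z(y,n)$.
\end{lemma}

\begin{proof}
Let $n\ge1$. Applying \eqref{eq:rec} to $u_j$ and shifting the index,
\[
 EZ(n,y)=(\ii\zeta^y)^{-1}\sum_{j+k=n}b_ju_ju_k(\ii\zeta^y)^{j-k}
 +\ii\zeta^y\sum_{j+k=n-2}b_{j+1}u_ju_k(\ii\zeta^y)^{j-k}.
\]
Both $b_j$ in the first sum and $b_{j+1}$ in the second equal $-\ii(\zeta^{n+j-k}-\zeta^{-n-j+k})$. Hence
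\begin{equation}\label{eq:wave}
\begin{aligned}
 EZ(n,y)={}&-\zeta^{n-y}Z(n+1,y+1)+\zeta^{-n-y}Z(n+1,y-1)\\
 &+\zeta^{n+y}Z(n-1,y+1)-\zeta^{y-n}Z(n-1,y-1).
\end{aligned}
\end{equation}
Interchange $n$ and $y$ and take complex conjugates. This shows that $(n,y)\mapsto Z(y,n)$ also satisfies \eqref{eq:wave} for $n,y\ge1$. By induction on $n+y$, a solution on $\{n,y\ge0,\ n\equiv y\bmod2\}$ is determined by its values with $\min(n,y)\le1$. It remains to compare these.

Clearly $Z(0,y)=0$ and $Z(1,y)=1$. For even $n$, the terms $(j,k)$ and $(k,j)$ of $Z(n,0)$ cancel, so $Z(n,0)=0$. For even $n\ge2$ and $y=0$, equation \eqref{eq:wave} now reads
\[
 0=-\ii b_{n/2}\bigl(Z(n+1,1)-Z(n-1,1)\bigr).
\]
Since $b_{n/2}\ne0$, we get $Z(n,1)=Z(1,1)=1$ for every odd $n$.
\end{proof}

For odd integers $n,y$ of either sign, let $W(n,y)$ be the integral of $Z(|n|,y)$ with respect to $\dd\nu(E)$. With $|n|=2h+1$, we obtain
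\begin{equation}\label{eq:W}
 W(n,y)=\sum_{|d|\le h}(-1)^d\rho_{h+d,h-d}\,e^{\pi\ii\alpha dy},\qquad W(n,y)=W(y,n)\in\R .
\end{equation}
The squares of the coefficients of this trigonometric polynomial sum to $\beta_n$.

\subsection{Three sampling estimates}
For the rest of this section, let $k$ and $x=T^k\alpha$ be as in Lemma~\ref{lem:recursive}, and write
\[
 q:=q_k,\qquad q':=q_{k+\ell(x)},\qquad D:=D_k,\qquad Q:=Q(x),\qquad M:=q'/D .
\]
With $P=p_{\ell(x)}(x)$ we have $q'=Qq+Pq_{k-1}$. By \eqref{eq:D}, $M-Q=(P-Qx)q_{k-1}/D$. Together with the best approximation property, this gives
\begin{equation}\label{eq:scales}
 D\ge q,\qquad q'\ge Qq,\qquad M\ge Q-\tfrac18,\qquad \distT{j\alpha}\ge1/D\quad(0<|j|<q).
\end{equation}
From now on $x$ denotes a real variable, and $\widehat\Phi(\xi):=\int_\R\Phi(x)e^{\pi\ii\xi x}\dd x$.

We need two inequalities of Montgomery and Vaughan \cite{MV1,MV2}; the second also plays a role in \cite{QW}. If the points $x_i$ are $1/D$-separated modulo $1$, then
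\begin{gather}
 \sum_i\Bigl|\sum_{|d|\le h}c_de^{2\pi\ii dx_i}\Bigr|^2\le(2h+1+D)\sum_{|d|\le h}|c_d|^2,\label{eq:sieve}\\
 \Bigl|\sum_{i\ne j}\frac{c_i\,\overline{c'_j}}{\sin\pi(x_i-x_j)}\Bigr|\le D\,\|c\|\,\|c'\| .\label{eq:hilbert}
\end{gather}
For odd $n$, put
\[
 Y_n:=\sum_{y\in\Omega_q}W(n,y)^2=\sum_{y\in\Omega_q}W(y,n)^2,\qquad \bar Y:=\sum_{y\in\Omega_q}\beta_y .
\]
The first expression for $Y_n$ bounds it from above, and the second one determines its averages.

\begin{lemma}\label{lem:sampling}
The following estimates hold.
\begin{enumerate}
\item $Y_n\le(|n|+D)\beta_n$ for every odd $n$.
\item $D^{-1}\sum_{n\in\Omega_{q'}}Y_n\ge(M-\pi/Q)\bar Y$.
\item Let $\Phi$ be real, even, continuous and $O(x^{-2})$ at infinity. If $|\widehat\Phi(\xi)|\le A(\pi\xi)^{-2}$ for $|\xi|\ge1$, then
\[
 \frac1D\sum_{n\text{ odd}}\Phi(n/D)Y_n\ge\Bigl(\int_0^\infty\Phi\dd x-\frac A6\Bigr)\bar Y .
\]
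\end{enumerate}
\end{lemma}

\begin{proof}
(1) The points $\alpha y/2$, $y\in\Omega_q$, are $1/D$-separated by \eqref{eq:scales}. Apply \eqref{eq:sieve} to \eqref{eq:W}.

For (2) and (3) it suffices to treat one $y\in\Omega_q$. Write $W(y,n)=\sum_dc_de^{\pi\ii\alpha dn}$, where $|d|<q/2$, the $c_d$ are real and $\sum c_d^2=\beta_y$. The points $d\alpha$ are again $1/D$-separated.

(2) Let $\eta$ be the difference between $q'\alpha$ and the nearest integer, so that $|\eta|\le1/q'$. Summing geometric progressions gives
\[
 \sum_{n\in\Omega_{q'}}W(y,n)^2=q'\beta_y+\sum_{d\ne d'}\tilde c_d\,\overline{\tilde c_{d'}}\,
 \frac{\sin\pi(d-d')\eta}{\sin\pi(d-d')\alpha},
\]
where $|\tilde c_d|=|c_d|$. Expand the numerator by the addition formula and use $|\sin\pi d\eta|\le\pi q/(2q')\le\pi/(2Q)$. Two applications of \eqref{eq:hilbert} bound the last sum by $\pi D\beta_y/Q$.

(3) By Poisson summation,
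\[
 \frac1D\sum_{n\text{ odd}}\Phi(n/D)W(y,n)^2=\frac12\sum_{d,d'}\sum_{l\in\Z}(-1)^lc_dc_{d'}\,\widehat\Phi\bigl(D((d-d')\alpha-l)\bigr).
\]
The terms with $d=d'$ and $l=0$ give $\beta_y\int_0^\infty\Phi$. For fixed $d$, the arguments of $\widehat\Phi$ form a $1$-separated set containing $0$. Using $|c_dc_{d'}|\le(c_d^2+c_{d'}^2)/2$, the remaining terms contribute at most $\beta_y\sum_{j\ge1}A(\pi j)^{-2}=A\beta_y/6$ in absolute value.
\end{proof}

\subsection{An auxiliary function}
Lemma~\ref{lem:sampling}(1) leads to the weight $g(x):=1/(1+|x|)$. We remove its high frequencies by means of the extremal minorants of Graham and Vaaler. Below, $\widehat g(\xi)$ is an improper integral.

\begin{lemma}\label{lem:F}
There is an even continuous function $F\ge0$, which is $O(x^{-2})$ at infinity, such that:
\begin{enumerate}
\item $\widehat F(\xi)=\widehat g(\xi)$ for $|\xi|\ge1$;
\item $\int_0^\infty F\dd x=\log2-\gamma+\frac23<0.783$, where $\gamma$ is Euler's constant;
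\item $(1+x)F(x)\ge1-0.55x^2$ for $0\le x\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t>0$ let
\[
 L_t(x):=\frac4{\pi^2}\cos^2\frac{\pi x}2\sum_{n\text{ odd}}e^{-t|n|}\Bigl(\frac1{(x-n)^2}-\frac{t\sgn n}{x-n}\Bigr).
\]
By \cite{GV} (see also \cite[Section~1]{CV}), $L_t$ is integrable, $L_t(x)\le e^{-t|x|}$, the transform $\widehat{L_t}(\xi)$ vanishes for $|\xi|\ge1$, and $\int_0^\infty(e^{-tx}-L_t(x))\dd x=1/t-1/\sinh t$. Define
\[
 F_1(x):=\int_0^\infty\bigl(e^{-t|x|}-L_t(x)\bigr)e^{-t}\dd t,\qquad
 F_2(x):=\Bigl(\frac{\sin(\pi x/2)}{\pi x/2}\Bigr)^2,\qquad F:=F_1+\tfrac23F_2 .
\]
Since $g(x)=\int_0^\infty e^{-t|x|}e^{-t}\dd t$ and $\widehat{F_2}(\xi)=0$ for $|\xi|\ge1$, we have (1). Assertion (2) follows from $\int_0^\infty F_2=1$ and $\int_0^\infty(1/t-1/\sinh t)e^{-t}\dd t=\log2-\gamma$.

Integrating termwise and using $\frac4{\pi^2}\cos^2\frac{\pi x}2\sum_{n\text{ odd}}(x-n)^{-2}=1$, we get
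\[
 F_1(x)=\frac4{\pi^2}\cos^2\frac{\pi x}2\sum_{n\text{ odd}}\frac{g(x)-g(n)-g'(n)(x-n)}{(x-n)^2}.
\]
For $x\ge0$, combining the terms $n$ and $-n$ yields
\[
 (1+x)F_1(x)=\frac8{\pi^2}\cos^2\frac{\pi x}2\,R(x),\qquad R(x):=\sum_{n=1,3,5,\dots}\frac{n^2-x}{(n+1)^2(n+x)^2}.
\]
So $F$ is continuous, and $R(x)\le\sum(n+x)^{-2}$ shows that $F=O(x^{-2})$.

Now let $0\le x\le1$. Each term of $R$ is convex there. Replacing the terms with $n\ge3$ by their tangents at $0$,
\[
 R(x)\ge\frac{1-x}{4(1+x)^2}+A_1-A_2x,\qquad A_1=\frac{\pi^2}{24}-\frac14,\quad A_2=\frac{\pi^2}{12}-\frac34 .
\]
Hence $(1+x)^2R(x)\ge\frac{\pi^2}{24}+(A_1-2A_2)x^2-A_2x^3\ge\frac{\pi^2}{24}(1-0.14x^2)$. The product formula for the cosine gives $\cos^2\frac{\pi x}2\ge(1-x^2)^2(1-0.47x^2)$, because $2(\pi^2/8-1)<0.47$. The alternating Taylor series of $F_2$ gives $F_2(x)\ge1-0.823x^2+0.222x^4$. Altogether,
\begin{align*}
 (1+x)F(x)&\ge\tfrac13(1-x)^2(1-0.61x^2)+\tfrac23(1+x)(1-0.823x^2+0.222x^4)\\
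 &\ge1-x^2(0.42+0.2x-0.148x^3).
\end{align*}
Since $0.2x-0.148x^3<0.09$ on $[0,1]$, we obtain (3).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:recursive}}
\begin{proof}
Put $c:=\psi(1)g(M)=\frac3{4(1+M)}$, and define the continuous functions
\[
 \Phi_0(x):=\bigl(\psi(x/M)g(x)-c\bigr)\one_{[-M,M]}(x),\qquad \Phi:=\Phi_0-F .
\]
The derivative of $g-\Phi_0$ is odd. It equals $(1-(1+x)^{-2})/(4M^2)$ on $(0,M)$ and $-(1+x)^{-2}$ on $(M,\infty)$, so its total variation on $\R$ is at most $5/M^2$. By Lemma~\ref{lem:F}(1) and two integrations by parts, $\Phi$ satisfies the hypotheses of Lemma~\ref{lem:sampling}(3) with $A=5/M^2$.

For odd $n$, consider the weights
\[
 \lambda_n:=\psi(n/q')\one_{\Omega_{q'}}(n)-\bigl(1-0.55\,n^2/q^2\bigr)\one_{\Omega_q}(n)\ge0 .
\]
Since $F\ge0$ and $D\ge q$, Lemma~\ref{lem:F}(3) gives
\[
 \frac{\lambda_n}{|n|+D}\ge\frac1D\Bigl(\Phi(n/D)+c\,\one_{\Omega_{q'}}(n)\Bigr).
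\]
As $Y_n\ge0$, the three parts of Lemma~\ref{lem:sampling} now yield
\begin{equation}\label{eq:Gamma}
 \sum_n\lambda_n\beta_n\ge\sum_n\frac{\lambda_nY_n}{|n|+D}\ge\Gamma\,\bar Y,
\end{equation}
where
\[
 \Gamma:=\int_0^M\frac{\psi(x/M)}{1+x}\dd x-\int_0^\infty F\dd x-\frac5{6M^2}-\frac{3\pi}{4Q(1+M)} .
\]
The first integral equals $\log(1+M)-\frac18+\frac{M-\log(1+M)}{4M^2}$. Its last term exceeds $5/(6M^2)$, because $M>7$. Moreover, \eqref{eq:scales} and $Q\ge8$ give
\[
 \log\frac{1+M}{Q+\frac12}\ge\frac{M+\frac12-Q}{1+M}\ge\frac3{8(1+M)}\ge\frac{3\pi}{4Q(1+M)} .
\]
Therefore
\[
 \Gamma+1\ge\log\bigl(Q+\tfrac12\bigr)+1-\tfrac18-0.783>\log\bigl(Q+\tfrac12\bigr)+0.09=G .
\]
Since $G/4>0.55$, inequality \eqref{eq:Gamma} gives
\[
 S(q')\ge\sum_{n\in\Omega_q}\Bigl(\Gamma+1-0.55\frac{n^2}{q^2}\Bigr)\beta_n\ge G\,S(q).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:golden}}

\subsection{The coefficients of the density of states}

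\begin{lemma}\label{lem:moments}
For every $\alpha\in\I$ and $k\ge0$, we have $\int u_{2k+1}\dd\cN=0$ and $\bigl|\int u_{2k}\dd\cN\bigr|=t_k(\alpha)$.
\end{lemma}

\begin{proof}
The polynomial $u_j$ has the parity of $j$, and a closed path on $\Z$ crosses each edge an even number of times. By \eqref{eq:dos}, this gives the first assertion. It also shows that
\[
 U(\theta):=\langle\delta_0,u_{2k}(J_\theta)\delta_0\rangle
\]
is a $1$-periodic trigonometric polynomial of degree at most $k$. Translation and reflection give, for $j\ge0$,
\[
 U(j\alpha)=U((-1-j)\alpha)=\langle\delta_j,u_{2k}(J^+)\delta_j\rangle=\int u_{2k}u_j^2\dd\mu .
\]
This vanishes for $j<k$. So $U$ has $2k$ distinct zeros modulo $1$, and
\[
 U(\theta)=C\prod_{j=-k}^{k-1}2\sin\pi(\theta-j\alpha)
\]
for some constant $C$. The value $U(k\alpha)$ is the ratio of the leading coefficients of $u_k^2$ and $u_{2k}$, which has modulus $P_{2k}/P_k^2$. Hence $|C|=P_k^{-2}$. By the $q$-binomial theorem, the mean of the product over $\theta$ is a unimodular multiple of the Gaussian binomial coefficient $\binom{2k}k_q$ at $q=e^{2\pi\ii\alpha}$. Its modulus is $P_{2k}/P_k^2$, and the second assertion follows.
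\end{proof}

\subsection{Growth off the real axis}

\begin{lemma}\label{lem:growth}
Let $\alpha$ be of bounded type. There is $C$ such that for all $n\ge2$, $E\in\R$ and $r>0$,
\[
 K_n(E+\ii r)\ge2^{\,n\cN(B(E,r))}e^{-C\log^2n}.
\]
\end{lemma}

\begin{proof}
Put $z=E+\ii r$ and $I=B(E,r)$. Since $K_n\ge1$ increases with $n$, after enlarging $C$ it suffices to bound $K_{n+1}(z)$ for even $n\ge2$. Let $\chi_n(\cdot,\theta)$ be the monic characteristic polynomial of the restriction of $J_\theta$ to $\{0,\dots,n-1\}$, and let $N_n(\theta)$ be the number of its zeros in $I$. All the zeros are real, so
\[
 |\chi_n(z,\theta)|^2\ge2^{N_n(\theta)}|\chi_n(E,\theta)|^2 .
\]

We average the logarithm of this inequality over $\theta$. Cutting one bond changes the number of eigenvalues in $I$ by at most $2$. Cutting $l$ consecutive blocks of length $n$ apart and letting $l\to\infty$, we find $\int_0^1N_n\dd\theta\ge n\cN(I)-2$. Next, $\chi_n(E,\cdot)$ is a trigonometric polynomial of degree $n/2$. Its top coefficient comes from the single term $\pm b_1(\theta)^2b_3(\theta)^2\cdots b_{n-1}(\theta)^2$ and has modulus $1$. As in Herman's subharmonicity argument \cite{He}, Jensen's formula gives $\int_0^1\log|\chi_n(E,\theta)|\dd\theta\ge0$. Hence for some $\theta$,
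\begin{equation}\label{eq:chi}
 |\chi_n(z,\theta)|^2\ge2^{\,n\cN(I)-2}.
\end{equation}

After clearing denominators, the connection formula \cite[Lemma~8.1]{QW} states that
\[
 \chi_n(z,\theta)=\sum_{h=0}^{n/2}(-1)^h\prod_{j=0}^{h-1}b_j(\theta)\prod_{j=h+1}^{n-h}b_j\prod_{j=n-h+1}^nb_j(\theta)\cdot u_{n-2h}(z).
\]
Each of the three products is at most $e^{C\log^2n}$ in modulus, uniformly in $\theta$. Indeed, the function $\max(\log|2\sin\pi x|,-\log n)$ has mean $O(1/n)$ and variation $O(\log n)$, while an orbit segment of length at most $n$ has unnormalized discrepancy $O(\log n)$; so Koksma's inequality \cite[Chapter~2]{KN} applies. The Cauchy--Schwarz inequality and \eqref{eq:chi} complete the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:golden}}
For the golden mean we need the following bound, which is proved in Section~\ref{sec:sudler}.

\begin{lemma}\label{lem:sudler}
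We have $\sum_{k\le n}t_k(\omega)^2=O(n^{0.0615})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:golden}]
Fix $0<d<1/(2+\tau)$, and take $\varepsilon>0$ so small that
\[
 \kappa:=1-d-(d+\varepsilon)(1+\varepsilon+\tau)>0 .
\]
For small $r$, let $X_r:=\{E:\cN(B(E,r))>r^d\}$. We show that $\cN(X_r)\lesssim r^{\kappa/2}$.

Choose a maximal $2r$-separated set $\{E_i\}\subset X_r$. The balls $B(E_i,r)$ are disjoint, so there are at most $r^{-d}$ points. Put $z_i=E_i+\ii r$ and
\[
 f(x):=\sum_i\frac{r^2}{(x-E_i)^2+r^2},\qquad f_j:=\int fu_j\dd\mu=r\sum_i\Imm w_j(z_i).
\]
Then $f\ge1/5$ on $X_r$, and $0\le f\lesssim1$ on $\R$.

Let $n=\lceil r^{-d-\varepsilon}\rceil$ and $c=\varepsilon/(d+\varepsilon)$. For $j\ge n$ we have $jr^d\ge j^c$. So if $r$ is small, Lemma~\ref{lem:growth} gives
\begin{equation}\label{eq:Kj}
 K_j(z_i)\ge\exp(j^c/2)\qquad(j\ge n).
\end{equation}
By Lemma~\ref{lem:m} it follows that
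\begin{equation}\label{eq:low}
 \sum_jf_j^2\le\int f^2\dd\mu\lesssim\int f\dd\mu=\sum_ir\Imm m(z_i)\lesssim r^{1-d}n^{1+\varepsilon}.
\end{equation}
For $l\le j$, orthogonality gives $\int u_lu_j(x-z)^{-1}\dd\mu=u_l(z)w_j(z)$. Bessel's inequality then yields $K_j(z_i)|w_j(z_i)|^2\le r^{-2}$. By \eqref{eq:Kj},
\begin{equation}\label{eq:high}
 |f_j|\le r^{-d}\exp(-j^c/4)\qquad(j\ge n).
\end{equation}

The identity $\int f\dd\cN=\sum_jf_j\int u_j\dd\cN$ holds for polynomials. It extends to our $f$, which is analytic near $[-4,4]$ and so is approximated there by polynomials at an exponential rate, while the $t_k$ grow at most polynomially. By Lemma~\ref{lem:moments}, \eqref{eq:low} and \eqref{eq:high},
\[
 \tfrac15\cN(X_r)\le\sum_kt_k|f_{2k}|\lesssim\bigl(n^\tau r^{1-d}n^{1+\varepsilon}\bigr)^{1/2}+r\lesssim r^{\kappa/2}.
\]

The Borel--Cantelli lemma along $r=2^{-l}$ now gives $\underline d_\cN\ge d$ at $\cN$-a.e.\ point. Let $d\uparrow1/(2+\tau)$ and apply \cite[Proposition~2.3(a)]{Fal}. The statement about $\omega$ follows from Lemma~\ref{lem:sudler}, since $1/2.0615>0.485$.
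\end{proof}

\section{Proof of Lemma~\ref{lem:sudler}}\label{sec:sudler}
We split the Sudler products along the Zeckendorf expansion, as in \cite{GKN,ATZ}, and show that each digit contributes a small factor to $t_k$.

\subsection{The factorization of \texorpdfstring{$t_k$}{t(k)}}
In this section $F_1=F_2=1$, $F_3=2,\dots$ are the Fibonacci numbers. Put $\eta_n:=F_n\omega-F_{n-1}=-(-\omega)^n$ and
\[
 g_n(x):=\prod_{j=1}^{F_n}|2\sin\pi(j\omega+x\eta_n)|,\qquad \Theta_n(x):=\frac{g_n(2x)g_n(2x+1)}{g_n(x)^4}\qquad(n\ge2).
\]
Since $\distT{j\omega}\ge|\eta_n|$ for $1\le j\le F_n$, each $\Theta_n$ is continuous on $[-\omega^2,\omega]$.

Every $k\ge1$ has a unique expansion $k=F_{n_1}+\dots+F_{n_l}$ with $n_l\ge2$ and gaps $h_i:=n_{i-1}-n_i\ge2$. Define $x_i$ by $x_i\eta_{n_i}=\eta_{n_1}+\dots+\eta_{n_{i-1}}$. Then
\begin{equation}\label{eq:xi}
 x_1=0,\qquad x_i=(-\omega)^{h_i}(1+x_{i-1}),
\end{equation}
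and $x_i\in[-\omega^2,\omega]$ by induction. Cut $P_k$ into consecutive blocks of lengths $F_{n_1},F_{n_2},\dots$, and cut $P_{2k}$ into blocks of lengths $F_{n_1},F_{n_1},F_{n_2},F_{n_2},\dots$. This gives
\begin{equation}\label{eq:factor}
 t_k(\omega)=\prod_{i=1}^l\Theta_{n_i}(x_i).
\end{equation}

\subsection{The estimate of one factor}
We use the theorem of Aistleitner, Technau and Zafeiropoulos \cite[Theorem~1]{ATZ}; for local uniformity see also \cite[Theorem~1]{GNZ}. In our normalization it says that $g_n$ converges locally uniformly on $\R$ to
\[
 g_\infty(x)=A|1+x|\,\Pi(1+2x),\qquad \Pi(v):=\prod_{j\ge1}\Bigl|1-\frac{v^2}{z_j^2}\Bigr|,\qquad z_j:=2\sqrt5\,j+1-2\{j\omega\},
\]
where $A>0$ is a constant. Here $z_1=\omega^{-3}$, and $z_j>9$ for $j\ge2$.

\begin{lemma}\label{lem:factor}
For all large $n$, we have $\Theta_n^2\le0.086$ on $[-\omega^2,\omega]$ and $\Theta_n^2\le0.024$ on $[-0.01,\omega]$.
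\end{lemma}

\begin{proof}
The identity $g_{n+1}(0)=g_n(0)g_{n-1}(-\omega)$ gives $g_\infty(-\omega)=1$, a value noted in \cite{ATZ}. As $\Pi(1-2\omega)\le1$, it follows that $A\ge\omega^{-2}$. Put $v=1+2x$, so that $0<v\le\sqrt5$. The functions $\Theta_n$ converge uniformly on $[-\omega^2,\omega]$ to
\[
 \Theta=\frac{16v}{A^2(1+v)^3}\cdot\frac{\Pi(2v-1)\Pi(2v+1)}{\Pi(v)^4}.
\]
The factor $j=1$ of the last quotient equals $16\omega^6\Lambda(v)$, where
\[
 \Lambda(v):=\frac{|1-\omega^2v^2|(1-\omega^4v^2)}{(1-\omega^6v^2)^4}.
\]
By the arithmetic--geometric mean and Bernoulli inequalities, each factor with $j\ge2$ is at most
\[
 \frac{\bigl(1-(4v^2+1)z_j^{-2}\bigr)^2}{1-4v^2z_j^{-2}}\le\exp\bigl(-(4v^2+2)z_j^{-2}\bigr).
\]
With $a=2+1/(2\sqrt5)$, we have $\sum_{j\ge2}z_j^{-2}\ge\frac1{20}\sum_{i\ge0}(a+i)^{-2}\ge\frac1{20}\bigl(\frac1a+\frac1{2a^2}\bigr)>0.0275$. Since $256\omega^{10}<2.0815$,
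\[
 \Theta\le2.0815\,\frac v{(1+v)^3}\,\Lambda(v)\,e^{-0.055(2v^2+1)} .
\]

The function $v/(1+v)^3$ has its maximum $4/27$ at $v=1/2$ and decreases afterwards. The function $\Lambda$ decreases on $[0,1/\omega]$, because $4\omega^6<\omega^2$. On $[1/\omega,\sqrt5]$ its numerator is at most $1/4$ and its denominator exceeds $0.27$, so $\Lambda<1$ there. Consequently,
\[
 \Theta\le
 \begin{cases}
 2.0815\cdot\frac4{27}\cdot e^{-0.055}<0.292,&0<v\le0.98,\\[2pt]
 2.0815\cdot0.1263\cdot0.6785\cdot0.8516<0.152,&0.98\le v\le1/\omega,\\[2pt]
 2.0815\cdot0.0902\cdot0.71<0.152,&1/\omega\le v\le\sqrt5 .
 \end{cases}
\]
As $0.292^2<0.086$ and $0.152^2<0.024$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sudler}}
\begin{proof}
By \eqref{eq:xi}, $x_i\ge-\omega^{10}>-0.01$ unless $h_i\in\{3,5,7,9\}$. Let $\sigma(h)=0.086$ for these four gaps, and $\sigma(h)=0.024$ for all other $h\ge2$. Only boundedly many of the indices $n_i$ are too small for Lemma~\ref{lem:factor}, and their factors are bounded. So \eqref{eq:factor} gives $t_k^2\lesssim\prod_{i=2}^l\sigma(h_i)$. With $\lambda=1.03$,
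\[
 \sum_{h\ge2}\sigma(h)\lambda^{-h}=\frac{0.024}{\lambda(\lambda-1)}+0.062\bigl(\lambda^{-3}+\lambda^{-5}+\lambda^{-7}+\lambda^{-9}\bigr)<0.777+0.209<0.99 .
\]
A positive integer $k<F_{N+1}$ is determined by $n_1\le N$ and its gaps, whose sum is at most $N$. Hence
\[
 \sum_{1\le k<F_{N+1}}t_k^2\lesssim N\lambda^N\sum_{l\ge1}\Bigl(\sum_{h\ge2}\sigma(h)\lambda^{-h}\Bigr)^{l-1}\lesssim N\lambda^N .
\]
Since $F_N$ is comparable to $\omega^{-N}$ and $\log1.03/\log(1/\omega)<0.0615$, the lemma is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATZ} C.~Aistleitner, N.~Technau and A.~Zafeiropoulos, \emph{On the order of magnitude of Sudler products}, Amer. J. Math. \textbf{145} (2023), 721--764; arXiv:2002.06602.

\bibitem{AK} A.~Avila and R.~Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. \textbf{164} (2006), 911--940.

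\bibitem{ALSZ} A.~Avila, Y.~Last, M.~Shamis and Q.~Zhou, \emph{On the abominable properties of the almost Mathieu operator with well-approximated frequencies}, Duke Math. J. \textbf{173} (2024), 603--672.

\bibitem{BJK} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, \emph{Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.

\bibitem{BGS} J.~Bellissard, I.~Guarneri and H.~Schulz-Baldes, \emph{Phase-averaged transport for quasi-periodic Hamiltonians}, Comm. Math. Phys. \textbf{227} (2002), 515--539.

\bibitem{CV} E.~Carneiro and J.~D.~Vaaler, \emph{Some extremal functions in Fourier analysis, II}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5803--5843.

\bibitem{Fal} K.~Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{GV} S.~W.~Graham and J.~D.~Vaaler, \emph{A class of extremal functions for the Fourier transform}, Trans. Amer. Math. Soc. \textbf{265} (1981), 283--302.

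\bibitem{GKN} S.~Grepstad, L.~Kaltenb\"ock and M.~Neum\"uller, \emph{A positive lower bound for $\liminf_{N\to\infty}\prod_{r=1}^N|2\sin\pi r\varphi|$}, Proc. Amer. Math. Soc. \textbf{147} (2019), 4863--4876.

\bibitem{GNZ} S.~Grepstad, M.~Neum\"uller and A.~Zafeiropoulos, \emph{On the order of magnitude of Sudler products II}, arXiv:2109.04342.

\bibitem{HLQZ} B.~Helffer, Q.~Liu, Y.~Qu and Q.~Zhou, \emph{Positive Hausdorff dimensional spectrum for the critical almost Mathieu operator}, Comm. Math. Phys. \textbf{368} (2019), 369--382.

\bibitem{He} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem{IK} M.~Iosifescu and C.~Kraaikamp, \emph{Metrical theory of continued fractions}, Kluwer, 2002.

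\bibitem{KN} L.~Kuipers and H.~Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.

\bibitem{Last} Y.~Last, \emph{Zero measure spectrum for the almost Mathieu operator}, Comm. Math. Phys. \textbf{164} (1994), 421--432.

\bibitem{LY} J.~Li and J.~You, \emph{The diffusion exponent of the critical almost Mathieu operator}, arXiv:2612.27780.

\bibitem{MV1} H.~L.~Montgomery and R.~C.~Vaughan, \emph{The large sieve}, Mathematika \textbf{20} (1973), 119--134.

\bibitem{MV2} H.~L.~Montgomery and R.~C.~Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{QW} Y.~Qu and P.~Wang, \emph{Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO}, arXiv:2611.33930.

\bibitem{WA} M.~Wilkinson and E.~J.~Austin, \emph{Spectral dimension and dynamics for Harper's equation}, Phys. Rev. B \textbf{50} (1994), 1420--1429.

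\end{thebibliography}
\end{document}
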